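\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\title[Large complex structure limits of Calabi-Yau hypersurfaces]{On the large complex structure limits of Calabi-Yau hypersurfaces in $\mathbb P^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mirror symmetry for Calabi-Yau hypersurfaces in $\mathbb P^n$ is based on their degeneration to the union of the coordinate hyperplanes. We prove that for $n\geq 4$ this is not their only large complex structure limit. The quintic threefold has a second one, at which the vanishing torus is three times a primitive class. In general there are at least $(n-2)^2/30$ inequivalent limits.
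\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry starts from a family of Calabi-Yau manifolds together with a large complex structure limit (LCSL), that is, a boundary point of the moduli space with maximally unipotent monodromy ([Mo]). The periods near this point determine the mirror map and the predicted numbers of rational curves. Different limits of one family can have different mirrors, so it is a basic problem to find the limits of a given family.

For hypersurfaces in a toric variety, the usual limit is the union of the toric divisors. Hosono, Lian, and Yau showed that exactly one period stays regular there, and their hyperplane conjecture describes all the other periods ([HLY1], [HLY2]). The conjecture was proved for $\mathbb P^n$ by Lian and Zhu ([LZ]), and recently in general by Lee ([L]). For $\mathbb P^n$, all of this takes place at the hypersurface $x_0x_1\cdots x_n=0$. Plane cubics and quartic surfaces have no other limit, as one sees by writing their moduli spaces as arithmetic quotients. No such description is available for $n\geq4$. To our knowledge it has not been known whether another limit exists, even for the quintic threefold.

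In this paper we show that other limits exist for every $n\geq4$. For the quintic, a new limit is given by
$$
u^2x^3+uv\,y^3+v^2z^3-3\,uv\,xyz=0 .
$$
This hypersurface shares the properties by which the toric limit is recognized. Every one-parameter degeneration to it has maximally unipotent monodromy, and exactly one period is regular at it. It is also equivalent to a boundary point of the $101$-dimensional moduli space which satisfies all the conditions in Morrison's definition. Yet it is not equivalent to the toric limit. Here two limits are called equivalent if they can be joined, in a normal crossing compactification, through boundary points with maximally unipotent monodromy. An equivalence class is called a \emph{cusp}. For instance, the limits given by the various triangulations in [HLY1] all lie in one cusp.

We distinguish cusps by the torus which vanishes in the degeneration. This torus is the expected fiber of the Strominger-Yau-Zaslow fibration ([SYZ]). Its homology class is primitive at the toric limit, and it is three times a primitive class at the limit above. We call this divisibility the \emph{index}. Every number $2^a3^b$ occurs as an index once $n$ is large enough, so the number of cusps tends to infinity with $n$.

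The proof has two main parts. First, we show that the index is constant along a cusp. This uses weak semistable reduction ([AK]) and the connectedness of the essential skeleton ([NX]). Second, we compute the index at our hypersurfaces. The complement of each one contains a free quotient of an algebraic torus by a finite group $G$, and its top homology is generated by the corresponding flat manifold. The tube over the vanishing torus is $|G|$ times this class. By Morse theory, the class remains primitive when the hypersurface is smoothed.

Families with several limits are well known in small numbers of moduli ([R], [HT]). For K3 surfaces, the zero-dimensional cusps of K\"ahler moduli spaces correspond to twisted Fourier-Mukai partners, and the order of the twist is a divisibility in the period lattice ([Ma]). Our index is modeled on this. The closest earlier work is that of Schimannek ([Sch]), who argued on physical grounds that a genus one fibration without a section gives rise to further large volume limits. His picture suggested our quintic (see Remark \ref{mirror}), although the proofs do not use it. We do not classify all the cusps, and we do not construct mirrors for the new ones.

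The paper is arranged as follows. In Section 2 we define cusps and their indices and state the main theorem. In Section 3 we prove that every cusp has an index. In Section 4 we compute the index and the regular period at our hypersurfaces. In Section 5 we verify Morrison's conditions.

\section{Large complex structure limits and their vanishing tori}

Let $n\geq2$ and $m=n-1$. Let $V$ be the space of forms of degree $n+1$ in $n+1$ variables. For $f\in\mathbb P(V)$ put
$$
Y_f=\{f=0\}\subset\mathbb P^n,\qquad X_f=\mathbb P^n\setminus Y_f,\qquad \Lambda_f=\HH_n(X_f,\mathbb Z).
$$
The group $\Lambda_f$ is free, because $X_f$ is smooth and affine of dimension $n$. The \emph{divisibility} of a nonzero class is the largest integer dividing it. The zero class has divisibility $0$.

Let $U\subset\mathbb P(V)$ be the set of smooth hypersurfaces. The \emph{periods} are the functions $\int_\gamma\Omega/f$ for $\gamma\in\Lambda_f$, where $\Omega$ is the standard generator of $\HH^0(\mathbb P^n,K_{\mathbb P^n}(n+1))$. For $f\in U$, the tube map $\HH_m(Y_f,\mathbb Z)\to\Lambda_f$ is surjective. It is an isomorphism for even $n$, and for odd $n$ its kernel is generated by the class of a linear section. We use it to regard $m$-cycles of $Y_f$ as elements of $\Lambda_f$. It identifies $\Lambda\otimes\mathbb Q$ with the primitive cohomology, a polarized variation of Hodge structure on $U$ of weight $m$ with $h^{m,0}=1$.

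\begin{define}
A \emph{degeneration} is a morphism from a smooth pointed algebraic curve $(S,0)$ to $\mathbb P(V)$ which sends $S\setminus\{0\}$ into $U$. We write $t$ for a parameter at $0$ and shrink $S$ freely. Let $N$ be the logarithm of the unipotent part of the monodromy. The degeneration is \emph{maximal} if $N^m\neq0$. In this case $N^m$ has rank one, and $\gamma$ will denote a generator of $\Lambda\cap\operatorname{im}N^m$.
\end{define}

Choose a smooth projective compactification $\bar U$ of $U$ with simple normal crossing boundary and with a morphism to $\mathbb P(V)$. A boundary point has commuting monodromy logarithms $N_i$, one for each boundary component through it. All their positive linear combinations have the same weight filtration $W$ ([CK]). Let $Z\subset\bar U$ be the set of points at which $(\sum N_i)^m\neq0$. It is a closed union of strata, and a degeneration is maximal if and only if its limit in $\bar U$ lies in $Z$.

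\begin{define}
A \emph{cusp} is a connected component of $Z$.
\end{define}

A morphism between two such compactifications has connected fibers, and it pulls back one set $Z$ to the other. Hence the set of cusps does not depend on $\bar U$. The connected group $PGL(n+1,\mathbb C)$ acts trivially on this set.

A \emph{semistable model} of a degeneration consists of a finite base change, a projective morphism $\pi:\mathcal Y\to S$, and a birational morphism over $S$ from $\mathcal Y$ to the family of hypersurfaces. We require $\mathcal Y$ to be smooth and $\mathcal Y_0$ to be a reduced simple normal crossing divisor. Such models exist, even with $\mathcal Y_t=Y_t$ for $t\neq0$ ([KKMS]). A \emph{corner} is a point $x$ where $m+1$ components of $\mathcal Y_0$ meet. Near a corner we have $t=z_0\cdots z_m$, and the \emph{vanishing torus} $T_x\subset\mathcal Y_t$ is defined by $|z_0|=\cdots=|z_m|$. Its image in $Y_t$ gives a class in $\Lambda_t$, up to sign.

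\begin{define}
A maximal degeneration has \emph{index} $k\geq1$ if, in every semistable model, each vanishing torus has class $0$ or $\pm k\gamma$, and the second case occurs. A cusp has \emph{index} $k$ if there is a dense Zariski open set $U^\circ\subset U$ such that every degeneration which meets $U^\circ$ and has its limit in the cusp has index $k$.
\end{define}

Morrison's notion of a limit involves the whole moduli space. Let $n\geq4$, so that the moduli space has dimension $r=h^{m-1,1}(Y_f)$.

\begin{define}[{[Mo]}]\label{Morrison}
A cusp contains a \emph{maximally unipotent boundary point} if there is a holomorphic map $\Delta^r\to\bar U$ from a polydisc with the following properties. It sends $0$ into the cusp and $(\Delta^*)^r$ into $U$, the induced family is versal at each point of $(\Delta^*)^r$, and
\begin{enumerate}
\item the monodromies around the coordinate hyperplanes are unipotent, with logarithms $N_1,\ldots,N_r$;
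\item $\dim W_0=\dim W_1=1$ and $\dim W_2=r+1$;
\item $N_1,\ldots,N_r$ give a basis of $\operatorname{Hom}(W_2/W_0,W_0)$.
\end{enumerate}
\end{define}

We now define our hypersurfaces. Put $Q_0=1$ and
\begin{eqnarray}
P&=&u^2x^3+uv\,y^3+v^2z^3-3\,uv\,xyz,\nonumber\\
Q_a&=&\prod_{i\in\mathbb Z/(a+1)}\bigl(u_ix_i^2-u_{i+1}y_i^2\bigr)\qquad(a\geq1).\nonumber
\end{eqnarray}
The degree of each of these forms equals its number of variables. Let $a,b\geq0$ satisfy $\deg Q_a+5b\leq n+1$. Define $D_{a,b}\in V$ to be the product of $Q_a$ and $b$ copies of $P$, taken in disjoint sets of variables, and of all the remaining variables. Thus $D_{0,0}$ is the toric limit, and $D_{0,1}=P$ when $n=4$.

Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq4$ and $\deg Q_a+5b\leq n+1$.
\begin{enumerate}[label=(\roman*)]
\item Every degeneration to $D_{a,b}$ is maximal, and all their limits lie in a single cusp $\mathfrak c_{a,b}$. Up to a scalar, exactly one nonzero period extends holomorphically across $D_{a,b}$.
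\item The cusp $\mathfrak c_{a,b}$ has index $2^a3^b$. In particular, these cusps are pairwise distinct.
\item The cusp $\mathfrak c_{a,b}$ contains a maximally unipotent boundary point.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is Proposition \ref{rankone}. By Theorem \ref{constant} every cusp has an index, which can therefore be computed on a general pencil through $D_{a,b}$. This is done in Proposition \ref{pencil}, and (ii) follows. Part (iii) is proved in Section 5.
\end{proof}

\begin{corollary}
Calabi-Yau hypersurfaces in $\mathbb P^n$ have a unique cusp if and only if $n\leq3$. They have at least $(n-2)^2/30$ cusps.
\end{corollary}

\begin{proof}
For $n\geq4$ the cusps $\mathfrak c_{0,0}$ and $\mathfrak c_{0,1}$ are distinct. Theorem \ref{main} applies to all lattice points of the triangle $a,b\geq0$, $3a+5b\leq n-2$, and their number is at least its area.

The cases $n=2,3$ are classical. The period map extends to a morphism from $\bar U$ to the Baily-Borel compactification, with connected fibers by the Torelli theorem. The set $Z$ is the preimage of the zero-dimensional boundary components, and there is only one of these ([Sc] for $n=3$).
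\end{proof}

\begin{remark}
Let $n$ be even and $(a,b)\neq(0,0)$. Then a nonzero vanishing torus $T$ at $\mathfrak c_{a,b}$ is not primitive in $\HH_m(Y_t,\mathbb Z)$. No diffeomorphism takes it to a vanishing torus of the toric limit. No cycle has intersection number $\pm1$ with $T$, so a fibration of $Y_t$ over the sphere with general fiber $T$ cannot have a section.
\end{remark}

\section{Constancy of the index along a cusp}

We need corners in families over a base of any dimension. A projective morphism $\pi:\mathcal Y\to S$ is \emph{weakly semistable} if $S$ is smooth and $\pi$ is toroidal without horizontal boundary, equidimensional, and has reduced fibers. By [AK, Theorem 0.3], a projective family with geometrically integral generic fiber becomes weakly semistable after an alteration of the base and a modification of the total space.

Suppose that $\pi$ is obtained in this way from a family of our hypersurfaces with smooth general member. Let $S^\circ$ be a dense open set, disjoint from the toroidal boundary, over which the fibers of $\pi$ map birationally to smooth hypersurfaces. Locally in the analytic topology, $\pi$ is a toric morphism. In such a chart let $\mathbb K\cong(\mathbb C^*)^m$ be the identity component of the kernel of the map of tori.

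We call $x\in\mathcal Y$ a \emph{corner} if it is fixed by $\mathbb K$. Equivalently, the dimensions of the cones of $x$ and $\pi(x)$ differ by $m$. Since the fibers are reduced, the nearby smooth fibers are connected in a neighborhood of a corner $x$. There they retract onto an orbit $T_x$ of the maximal compact subgroup of $\mathbb K$. Let $d(x)$ be the divisibility of $T_x$ in $\Lambda_s$, for $s\in S^\circ$ near $\pi(x)$. For a semistable model these notions agree with those of Section 2.

\begin{lemma}\label{corners}
\begin{enumerate}[label=(\alph*)]
\item The set of corners is closed, and $d$ is locally constant on it.
\item Let $(S',0)\to(S,s)$ be a smooth pointed curve meeting $S^\circ$. After any sufficiently divisible base change, the pullback of $\mathcal Y$ has a toroidal resolution which is a semistable model. Its corners map onto the corners of $\mathcal Y_s$, and corresponding tori are homologous up to sign.
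\end{enumerate}
\end{lemma}

\begin{proof}
In a chart, the corners are the fixed points of $\mathbb K$, and their tori are orbits of one compact group. This gives (a). The pullback to $S'$ is weakly semistable ([AK, \S6]), with the same groups $\mathbb K$, and the resolution exists by [KKMS]. In a chart the resolution is proper and $\mathbb K$-equivariant, and it is an isomorphism away from the central fiber. So it maps the fixed points onto the fixed points and does not change the nearby orbits.
\end{proof}

The next proposition is a homological form of the equality of residues in [BJ, \S7].

\begin{prop}\label{arc}
Every maximal degeneration has an index. If a degeneration is not maximal, then all vanishing tori of its semistable models are zero in $\Lambda_t$.
\end{prop}

\begin{proof}
In a semistable model, the tori $T_x$ span the image of $N^m$ on $\HH_m(\mathcal Y_t,\mathbb Q)$. This is dual to the description of $\Gr^W_{2m}$ by residues at the corners ([St]). The map $\HH_m(\mathcal Y_t,\mathbb Q)\to\Lambda_t\otimes\mathbb Q$ is surjective and commutes with $N$. This proves the second statement. In the maximal case it shows that $T_x=c_x\gamma$, with integers $c_x$ that are not all zero.

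We must show that the nonzero numbers $|c_x|$ are all equal, in all models. By Lemma \ref{corners}(b), it is enough to compare models over the same base. Let $\omega$ be a local generator of $\pi_*K_{\mathcal Y/S}$. This line bundle does not depend on the model. The form $\eta=\omega\wedge dt/t$ is regular apart from logarithmic poles along $\mathcal Y_0$. At a corner $x$ write
$$
\eta=g\,\frac{dz_0}{z_0}\wedge\cdots\wedge\frac{dz_m}{z_m}.
$$
Integrating $\omega$ over $T_x$ and letting $t\to0$ gives
$$
g(x)=\pm c_x\lambda,\qquad \lambda=(2\pi i)^{-m}\lim_{t\to0}\int_\gamma\omega .
$$
Here $\lambda\neq0$, because the limit of $F^m$ maps onto $\Gr_{2m}^W$. So it suffices to show that the nonzero residues $g(x)$ agree up to sign.

Suppose first that $\mathcal Y_t=Y_t$ for $t\neq0$. The corners with $g(x)\neq0$ are then the $m$-simplices of the essential skeleton ([MN, Theorem 4.5.5]). By [NX, \S4.1] the skeleton is a pseudo-manifold. That is, each $(m-1)$-simplex lies in at most two $m$-simplices, and any two $m$-simplices are joined by a chain in which consecutive members share an $(m-1)$-simplex. A shared simplex corresponds to a compact curve in $\mathcal Y_0$. The residue of $\eta$ along this curve is a $1$-form whose only poles are the two corners in question. Its residues there are opposite, and the claim follows for this model.

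Now let $x$ be a corner of an arbitrary model with $g(x)\neq0$, and let $\mathcal Y'$ be a model of the kind just treated. Let $\nu$ be a monomial valuation at $x$ whose weights are linearly independent over $\mathbb Q$. The log discrepancy of $\eta$ along $\nu$ is zero. Hence $\nu$ is also monomial on $\mathcal Y'$, and $\eta$ generates the sheaf of logarithmic forms at its center $x'$ ([MN, 4.4.5]). Since $\nu$ has rational rank $m+1$, the point $x'$ is a corner.

The values of the coordinates $z_i$ at $x$ form a basis of the value group, and so do those of the coordinates $z_i'$ at $x'$. Therefore
$$
z_i'=\kappa_i(1+\epsilon_i)\prod_j z_j^{A_{ij}},\qquad \kappa_i\in\mathbb C^*,\quad\nu(\epsilon_i)>0,\quad A\in GL(m+1,\mathbb Z).
$$
The derivations $z_j\partial/\partial z_j$ do not decrease $\nu$. So the ratio of the two logarithmic volume forms is $\det A$ plus a function of positive value. Thus $\eta$ has residue $\pm g(x)$ at $x'$.
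\end{proof}

\begin{theorem}\label{constant}
Every cusp has an index.
\end{theorem}

\begin{proof}
Apply weak semistable reduction to the family of hypersurfaces over $\bar U$. We obtain an alteration $\rho:S\to\bar U$ and a family $\pi:\mathcal Y\to S$. Put $U^\circ=U\setminus\rho(S\setminus S^\circ)$. By Lemma \ref{corners}(a), the set $E$ of corners with $d(x)\neq0$ is compact.

Let $s\in S$, and take any curve through $s$ whose image meets $U^\circ$. Apply Lemma \ref{corners}(b) and Proposition \ref{arc} to it. We find that $s\in\pi(E)$ if and only if $\rho(s)\in Z$. In that case $d$ has a single value $k(s)$ on $E\cap\mathcal Y_s$, and this is the index of the degeneration given by the curve. The map $E\to\rho^{-1}(Z)$ is a continuous surjection of compact spaces, and $d$ is locally constant. So $k$ is locally constant on $\rho^{-1}(Z)$.

Next we show that $k$ is constant on the fiber of $\rho$ over a point $z\in Z$. Choose a curve in $\bar U$ which is smooth at $z$ and meets $U^\circ$. Let $S\to S_1\to\bar U$ be the Stein factorization. By the going-down theorem, the curve lifts, after base change, through any given point of $S_1$ over $z$. By properness it then lifts to $S$. So its index is the value of $k$ on every connected component of $\rho^{-1}(z)$.

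Thus $k$ descends to a locally constant function on $Z$. Any maximal degeneration meeting $U^\circ$ lifts to $S$ after base change, so its index is the value of this function at its limit.
\end{proof}

\section{The index of $\mathfrak c_{a,b}$}

A cycle in the complement of a hypersurface also lies in the complements of all nearby hypersurfaces. For any $D\in\mathbb P(V)$ this defines a map $\Lambda_D\to\Lambda_f$, for $f$ near $D$. Its injectivity is proved in [HLZ]. We need the following integral statement, whose proof is the argument of Andreotti and Narasimhan for Runge pairs ([AN]).

\begin{lemma}\label{Morse}
The map $\Lambda_D\to\Lambda_f$ is injective and has free cokernel. In particular it preserves divisibility.
\end{lemma}

\begin{proof}
Let $\theta_f=|f(x)|^2/\|x\|^{2n+2}$, a smooth function on $\mathbb P^n$. The function $\theta_D$ is real algebraic, so it has no critical value in $(0,\epsilon]$ for some $\epsilon>0$. Put $M_f=\{\theta_f\geq\epsilon\}$. Then $M_D$ is a deformation retract of $X_D$, and $M_f$ is a small isotopic deformation of $M_D$ for $f$ near $D$.

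The function $-\log\theta_f$ is a strictly plurisubharmonic exhaustion of $X_f$. After a small perturbation, its critical points are nondegenerate of index at most $n$. So $X_f$ is obtained from $M_f$, up to homotopy, by attaching cells of dimension at most $n$. Hence $\HH_{n+1}(X_f,M_f)=0$ and $\HH_n(X_f,M_f)$ is free. The lemma follows from the exact sequence of the pair.
\end{proof}

From now on $D=D_{a,b}$. We call the variables $u,v$ in the copies of $P$, and the variables $u_i$ in $Q_a$, the \emph{base variables}. Let $X^\circ\subset X_D$ be the open set where they are all nonzero.

\begin{lemma}\label{cover}
We have $X^\circ=\mathbb T/G$, where $\mathbb T\cong(\mathbb C^*)^n$ and $G$ is a group of order $2^a3^b$ acting freely. Each element of $G$ is a group automorphism of determinant $1$ followed by a translation by a torsion point, and distinct elements have distinct linear parts. For general $F\in V$, the Newton polytope of the Laurent polynomial $F/D$ on $\mathbb T$ has a vertex which is a primitive lattice vector.
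\end{lemma}

\begin{proof}
We first work on the cone over $X^\circ$, one factor of $D$ at a time. For $P$, let $\zeta=e^{2\pi i/3}$ and put
$$
v=\sigma^3u,\qquad w_j=x+\zeta^j\sigma y+\zeta^{2j}\sigma^2z\quad(j=0,1,2).
$$
Then $P=u^2w_0w_1w_2$. So the torus with coordinates $u,\sigma,w_0,w_1,w_2$ is a triple cover of $\{uvP\neq0\}$. A generator of the covering group multiplies $\sigma$ by $\zeta$ and permutes the $w_j$ cyclically.

For $Q_a$ with $a\geq1$, put
$$
u_{i+1}=\sigma_i^2u_i,\qquad \prod_i\sigma_i=1,\qquad w_i^\pm=x_i\pm\sigma_iy_i .
$$
Then $Q_a=\prod_iu_iw_i^+w_i^-$. So the torus with coordinates $u_0,\sigma_1,\ldots,\sigma_a$ and $w_i^\pm$ is a cover of $\{Q_a\prod_iu_i\neq0\}$ of degree $2^a$. A covering transformation changes the signs of an even number of the $\sigma_i$ and exchanges the corresponding pairs $w_i^\pm$.

We count each remaining variable of $D$ as one more coordinate $w$. Let $\mathbb T$ be the product of all these tori modulo the scalars, which act on the $u$'s and $w$'s and fix the $\sigma$'s. The product $G$ of the covering groups acts freely on $\mathbb T$, because it acts freely on the $\sigma$'s. Its linear parts are distinct even permutations of the $w$'s.

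Finally, for general $F$ the lowest power of any one coordinate $w$ in $F/D$ is $w^{-1}$. A vertex of the Newton polytope at which this exponent is attained is primitive.
\end{proof}

Let $\mathbb T_c\subset\mathbb T$ be the maximal compact subgroup. By Lemma \ref{cover}, $C=\mathbb T_c/G$ is a closed orientable flat $n$-manifold, and it is a deformation retract of $X^\circ$.

\begin{prop}\label{homology}
The group $\Lambda_D$ is infinite cyclic, generated by $C$.
\end{prop}

\begin{proof}
The class of $C$ generates $\HH_n(X^\circ,\mathbb Z)\cong\mathbb Z$. By Poincar\'e duality it is enough to show that $\HH^n_c(X^\circ,\mathbb Z)\to\HH^n_c(X_D,\mathbb Z)$ is an isomorphism. This will follow if $\HH^j_c(X_D\setminus X^\circ,\mathbb Z)=0$ for $j\leq n$.

Stratify $X_D\setminus X^\circ$ by the set of base variables which vanish. On $X_D$ the variables $u,v$ of one copy of $P$ cannot vanish together, nor can $u_i$ and $u_{i+1}$. We have
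$$
P|_{u=0}=v^2z^3,\qquad P|_{v=0}=u^2x^3,
$$
and $Q_a|_{u_i=0}$ does not involve $x_i$ or $y_{i-1}$. So each vanishing base variable removes two further variables from $D$.

A stratum of codimension $c\geq1$ is therefore a vector bundle of rank $2c$ over the complement of a hypersurface in $\mathbb P^{n-3c}$. This complement is smooth and affine, so its cohomology with compact supports vanishes below degree $n-3c$. That of the stratum then vanishes below degree $4c+(n-3c)=n+c$.
\end{proof}

\begin{prop}\label{rankone}
Every degeneration to $D$ is maximal, and their limits lie in one cusp. The periods which extend holomorphically across $D$ are the multiples of
\begin{eqnarray}
\Pi(D+F)&=&\sum_{j\geq0}(-1)^j\,\operatorname{CT}\bigl((F/D)^j\bigr),\label{period}
\end{eqnarray}
where $\operatorname{CT}$ denotes the constant term of a Laurent polynomial on $\mathbb T$.
\end{prop}

\begin{proof}
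The class $|G|\,C$ is the image of a generator of $\HH_n(\mathbb T,\mathbb Z)$. So $C$ lies in $W_0\HH^n_c(X_D,\mathbb Q)$. The map $\HH^m(Y_D,\mathbb Q)\to\HH^n_c(X_D,\mathbb Q)$ is surjective, so by strictness $C$ comes from $W_0\HH^m(Y_D,\mathbb Q)$. For any degeneration to $D$, specialization is a morphism from $\HH^m(Y_D,\mathbb Q)$ to the limit mixed Hodge structure. By Lemma \ref{Morse} it does not kill this class. Hence the limit has $W_0\neq0$, which means $N^m\neq0$.

It follows that the fiber of $\bar U\to\mathbb P(V)$ over $D$ lies in $Z$. This fiber is connected, so it lies in one cusp.

The periods satisfy the tautological system of $\mathbb P^n$, which is the extended GKZ-system of [LZ]. By [HLZ, Theorem 1.4], its space of holomorphic solution germs at $D$ has dimension $\dim\HH_n(X_D,\mathbb C)=1$. The substitutions in Lemma \ref{cover} pull $\Omega/D$ back to a nonzero invariant volume form on $\mathbb T$. So the holomorphic period $\int_C\Omega/(D+F)$ is a nonzero multiple of (\ref{period}).
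\end{proof}

\begin{prop}\label{pencil}
For general $F\in V$, the degeneration $D+tF$ has index $|G|=2^a3^b$.
\end{prop}

\begin{proof}
Choose a $G$-invariant smooth projective fan for $\mathbb T$ which refines the normal fan of the Newton polytope of $F/D$ (see [CHS]). After a barycentric subdivision, no two rays of a cone are conjugate under $G$. Since the linear parts act faithfully, $G$ then permutes the maximal cones freely. Let $\bar{\mathbb T}$ be the toric variety of this fan.

Let $-c$ be a primitive vertex of the Newton polytope. Choose a maximal cone inside its normal cone, with toric coordinates $z_1,\ldots,z_n$. For every $F'\in V$ the function $z^cF'/D$ is a polynomial in $z$, and for $F'=F$ it is nonzero at $z=0$. So the covering map extends near $z=0$ to a holomorphic map $\phi$ to $\mathbb P^n$, and $D/F$ is a unit times $z^c$.

For small $\epsilon$ let $T=\{|z_1|=\cdots=|z_n|=\epsilon\}$. It is homologous in $\mathbb T$ to $\pm\mathbb T_c$, so
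\begin{eqnarray}
\phi_*T&=&\pm|G|\,C\quad\text{in }\Lambda_D.\label{multiple}
\end{eqnarray}
All $c_i$ are positive, since otherwise $\phi(T)$ would bound in $X_D$. Multiplying one coordinate by a unit, we may assume that $-D/F=z^c$. Then $Y_{D+tF}$ pulls back to $\{z^c=t\}$.

Let $t\neq0$ be small. The cone $\{|z_1|=\cdots=|z_n|\leq\epsilon\}$ has boundary $T$. It meets $\{z^c=t\}$ transversely in a single $m$-torus $T'$, because $c$ is primitive. So $\phi_*T$ is, up to sign, the class in $\Lambda_{D+tF}$ of the tube over $\phi(T')$. By (\ref{multiple}), Proposition \ref{homology} and Lemma \ref{Morse}, this class has divisibility $|G|$.

It remains to see that $T'$ is a vanishing torus. The quotient $\bar{\mathbb T}/G$ is birational to $\mathbb P^n$, hence to the total space of the pencil. Since $G$ acts freely at $z=0$, the $z_i$ are local coordinates at the image $o$ of this point. Near $o$ the birational map is a morphism and $t=z^c$. Resolve the singularities, the birational map and the central fiber without changing a neighborhood of $o$. The construction of [KKMS] then gives a semistable model by base change, normalization and toroidal subdivision. As in Lemma \ref{corners}(b), it has a corner over $o$, and the torus of this corner is homologous to $\pm T'$.
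\end{proof}

This completes the proof of parts (i) and (ii) of Theorem \ref{main}.

\begin{remark}\label{mirror}
The two limits of the quintic are the members $\psi=1$ and $\psi=\infty$ of the pencil
$$
u^2x^3+uv\,y^3+v^2z^3-3\psi\,uv\,xyz .
$$
Its members are singular and invariant under a two-dimensional torus. Their quotients are birational to the curves $\xi_1+\xi_2+\xi_3=3\psi$, $\xi_1\xi_2\xi_3=1$, which are mirror to plane cubics. Transposing the exponents presents the mirror quintic birationally as a family of plane cubics, with monomials $X^3,Y^3,Z^3,X^2Y,YZ^2$ and $XYZ$. Following [Sch], one expects the mirror at $\mathfrak c_{0,1}$ to be a noncommutative resolution of the Jacobian of this family, twisted by a Brauer class of order three. We neither prove nor use this.
\end{remark}

\section{Morrison's conditions}

Let $n\geq4$ and $\mathfrak c=\mathfrak c_{a,b}$. We show that some point of $\mathfrak c$ has $r$ independent monodromy logarithms in the sense of Definition \ref{Morrison}(3). If there were fewer, the canonical coordinates attached to them would have compact fibers along which the complex structure varies. We will see that this is impossible.

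To each boundary stratum of $\bar U$ attach the cone $\sigma=\mathbb R_{\geq0}^I$, where $I$ is the set of boundary components containing it. These cones form a finite complex. We say that $\sigma$ \emph{belongs to} $\mathfrak c$ if its stratum lies in $\mathfrak c$. Every cone having $\sigma$ as a face then belongs to $\mathfrak c$ too.

Let $\sigma$ belong to $\mathfrak c$. Write $H=\Lambda\otimes\mathbb R$ with its polarization $\langle\ ,\ \rangle$, and $N_y=\sum y_iN_i$ for $y\in\mathbb R^I$. We take limit Hodge filtrations on local covers where the monodromy is unipotent. Since $h^{m,0}=1$, the limit $F^m$ is the piece $I^{m,m}$ of the Deligne splitting, and
$$
W_0=W_1=\mathbb R\gamma,\qquad W_{2m-2}=W_{2m-1}=\gamma^\perp,\qquad \Gr^W_{2m-2}\otimes\mathbb C\cong I^{m-1,m-1}.
$$
In particular $\dim\Gr^W_{2m-2}\leq r$. Choose a rational class $g$ with $\langle\gamma,g\rangle=1$. Define polynomial maps $p_\sigma$ and $\psi_\sigma$ on $\mathbb R^I$ by
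$$
N_y^mg=\pm p_\sigma(y)\gamma,\qquad \psi_\sigma(y)=N_y^{m-1}g\in H/\mathbb R\gamma,
$$
with the sign chosen so that $p_\sigma>0$ in the interior of $\sigma$. They do not depend on $g$, and they are compatible with faces that belong to $\mathfrak c$. The pair $(\gamma,\psi_\sigma)$ is well defined up to a common sign. If $y^1,\ldots,y^m$ are interior points of $\sigma$, then $N_{y^1}\cdots N_{y^m}g\neq0$ by the mixed hard Lefschetz theorem ([C]). By continuity, the coefficients of $p_\sigma$ are nonnegative.

Let $K_\sigma$ be the kernel of the map $\mathbb R^I\to\Gr^W_{2m-2}$, $y\mapsto N_yg$, and put $L_\sigma=\mathbb R^I/K_\sigma$.

\begin{lemma}\label{Lorentz}
The maps $p_\sigma$ and $\psi_\sigma$ factor through $L_\sigma$. At an interior point of $\sigma$, the Hessian of $p_\sigma$ has signature $(1,\dim L_\sigma-1)$ on $L_\sigma$. If a face $\tau$ of $\sigma$ belongs to $\mathfrak c$, then $L_\tau$ is naturally a subspace of $L_\sigma$.
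\end{lemma}

\begin{proof}
The operator $N_y$ maps $F^m$ into $I^{m-1,m-1}$, so $y\in K_\sigma$ if and only if $N_yF^m=0$. We may compute $p_\sigma$ and $\psi_\sigma$ with a generator of $F^m$ in place of $g$, which gives the first claim. The second is the Hodge-Riemann relation on $\Gr^W_{2m-2}$ ([CKS]).

It follows that $K_\sigma$ is exactly the group of translations preserving $p_\sigma$. Hence $K_\sigma\cap\operatorname{span}\tau\subset K_\tau$. Conversely, the condition $N_yF^m=0$ passes from the stratum of $\tau$ to its closure, so $K_\tau\subset K_\sigma$.
\end{proof}

Let $e\leq r$ be the largest dimension of $L_\sigma$ among the cones belonging to $\mathfrak c$. We call such a cone \emph{full} if $\dim L_\sigma=e$. Fix a full cone $\sigma_0$, and write $L,p,\psi$ for its data. In the image of its interior, fix a point $y_0\in L$ lying on no rational hyperplane.

Consider pairs $(\sigma,h)$, where $\sigma$ is full, $h:L\to L_\sigma$ is a rational isomorphism, and $h(y_0)$ lies in the image of $\sigma$. Two pairs are \emph{adjacent} if one cone is a face of the other and the maps $h$ agree under Lemma \ref{Lorentz}. A \emph{chart} is a pair which can be joined to $(\sigma_0,\mathrm{id})$ by a chain of adjacent pairs. In a chart we have $p_\sigma\circ h=p$, and $(\gamma,\psi_\sigma\circ h)$ is a parallel transport of $\pm(\gamma,\psi)$.

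If $(\sigma,h)$ is a chart, then every cone having $\sigma$ as a face gives an adjacent chart, by the maximality of $e$. So does every face $\tau$ of $\sigma$ whose image contains $h(y_0)$. Indeed, $\tau$ belongs to $\mathfrak c$ because $p(y_0)>0$, and it is full because $y_0$ lies on no rational hyperplane.

Let $B\subset H/\mathbb R\gamma$ be the span of $\psi(L)$, a rational subspace. For $\beta\in B$ define $\ell_\beta\in L^*$ by $N_y\beta=\ell_\beta(y)\gamma$. These forms span $L^*$, since they include the differentials of $p$ at all points. Each $\beta$ is a linear combination of values of $\psi$. So a chart determines a transport of the pair $(\gamma,\beta)$ to its stratum, uniquely up to a common sign.

\begin{lemma}\label{finite}
There are only finitely many charts.
\end{lemma}

\begin{proof}
For a chart $(\sigma,h)$, let $\nu_i\in L$ be the vectors which $h$ sends to the images of the generators of $\sigma$. They determine $h$. A fixed multiple of every $N_i$ preserves $\Lambda$. So for $\beta\in B$ coming from $\Lambda$, the numbers $\ell_\beta(\nu_i)$ have bounded denominators. Hence the $\nu_i$ lie in a lattice in $L$ which does not depend on the chart.

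Let $R$ be the Hessian of $p$ at $y_0$. The coefficients of $p_\sigma$ are nonnegative, so $R(\nu_i,\nu_i)\geq0$ and $R(\nu_i,y_0)\geq0$. Since $R$ is Lorentzian and $R(y_0,y_0)>0$, the sets
$$
\{\nu\in L:\ R(\nu,\nu)\geq0,\ \ 0\leq R(\nu,y_0)\leq M\}
$$
are compact. So there is $\epsilon>0$, independent of the chart, with $R(\nu_i,y_0)\geq\epsilon$ whenever $\nu_i\neq0$.

Write $y_0=\sum\lambda_i\nu_i$ with $\lambda_i\geq0$, and with $\lambda_i=0$ when $\nu_i=0$. Then $\lambda_i\leq R(y_0,y_0)/\epsilon$. By Euler's formula,
$$
R(\nu_i,y_0)=(m-1)\frac{\partial p_\sigma}{\partial y_i}(\lambda).
$$
There are finitely many cones $\sigma$, so this is bounded independently of the chart. Only finitely many possibilities remain for the $\nu_i$.
\end{proof}

\begin{prop}\label{rank}
We have $e=r$.
\end{prop}

\begin{proof}
Choose classes $\beta_1,\ldots,\beta_e\in B$ coming from $\Lambda$, such that the forms $\ell_j=\ell_{\beta_j}$ are independent and the cone $\kappa=\{\ell_1\geq0,\ldots,\ell_e\geq0\}$ is a small neighborhood of the ray through $y_0$. Distinct charts $(\sigma,h)$ and $(\sigma,h')$ send $y_0$ to distinct points, since $h$ and $h'$ are rational. These points lie on distinct rays, since $p_\sigma$ takes the same positive value at them. So by Lemma \ref{finite} we may assume the following.
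\begin{enumerate}[label=(\alph*)]
\item For distinct charts $(\sigma,h)$ and $(\sigma,h')$, the cones $h(\kappa)$ and $h'(\kappa)$ meet only at $0$.
\item In a chart $(\sigma,h)$, the image of a face of $\sigma$ meets $h(\kappa\setminus\{0\})$ only if it contains $h(y_0)$.
\end{enumerate}

Take a smooth subdivision of the cone complex such that, in each chart, the preimage of $h(\kappa)$ in $\sigma$ is a union of cones. Let $\bar U'\to\bar U$ be the corresponding modification. Call a new cone \emph{marked} if, in some chart, it maps into $h(\kappa)$ and its image meets the interior of $h(\kappa)$. By (a) and (b), a marked cone determines a unique such chart on the smallest old cone containing it. A cone with a marked face is marked, and their charts are adjacent or equal. So the strata of the marked cones form a nonempty compact set $A\subset\bar U'$.

Let $\omega$ be a local holomorphic volume form on the fibers. Near a point of $A$, transport $\beta_j$ by the chart of that point, lift it to $\Lambda$, and put
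$$
q_j=\exp\Bigl(\pm2\pi i\,\frac{\langle\beta_j,\omega\rangle}{\langle\gamma,\omega\rangle}\Bigr).
$$
The lift is unique modulo $\mathbb Z\gamma$, so $q_j$ is single-valued. Let $s_k$ be the boundary coordinates at the point, and $\mu_k\in\kappa$ the images of the corresponding generators. We have $\langle\gamma,F^m\rangle\neq0$. With the right choice of sign, the nilpotent orbit theorem therefore gives
$$
q_j=(\text{unit})\cdot\prod_ks_k^{\ell_j(\mu_k)} .
$$
So the $q_j$ are holomorphic, and their common zero set near the point is $A$. These germs agree along $A$. They define a holomorphic map $q$ from a neighborhood of $A$ to $\mathbb C^e$, with $q^{-1}(0)=A$.

Since $A$ is compact, we may shrink the neighborhood so that $q$ is a proper map to a ball. Let $\Phi$ be an irreducible component of a fiber of $q$, chosen to meet $U$. It is compact, and $\dim\Phi\geq\dim U-e$. On $\Phi\cap U$ consider
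$$
\varphi=\log\frac{|\langle\gamma,\omega\rangle|^2}{\|\omega\|^2}.
$$
This is a potential for the Weil-Petersson form, so it is plurisubharmonic. It is bounded above, because $\varphi\leq\log\|\gamma\|^2$ and the Hodge norm of a class killed by all the $N_i$ is locally bounded ([CKS]). So $\varphi$ extends to a plurisubharmonic function on a resolution of $\Phi$, and it is constant.

Thus the Weil-Petersson form vanishes on $\Phi\cap U$. This form is semipositive, and its null space is the kernel of the Kodaira-Spencer map, which has dimension $\dim U-r$. Hence $\dim\Phi\leq\dim U-r$, and $e\geq r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $\sigma$ be a full cone. By Proposition \ref{rank}, $L_\sigma\to\Gr^W_{2m-2}$ is an isomorphism of spaces of dimension $r$. Choose sufficiently divisible integral points $y^1,\ldots,y^r$ in the interior of $\sigma$ which give a basis of $L_\sigma$. They are the exponents of a monomial map $\Delta^r\to\bar U$ centered at a point of the stratum of $\sigma$.

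The monodromies on $(\Delta^*)^r$ are unipotent, with logarithms $N_{y^1},\ldots,N_{y^r}$. The polarization makes $W_2/W_0$ dual to $\Gr^W_{2m-2}$, so conditions (2) and (3) of Definition \ref{Morrison} hold. Finally, the lines $N_{y^j}F^m$ span $F^{m-1}/F^m$. So the logarithmic Kodaira-Spencer map is an isomorphism at the origin, and the family is versal on a smaller punctured polydisc.
\end{proof}

\end{document}
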